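\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fri}{\mathfrak{i}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
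\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Dirac eigenvalues and characteristic numbers]{Dirac eigenvalues and characteristic numbers under collapse without a diameter bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed spin $n$-manifold with $|\sec|\le 1$, the Euler characteristic and all Pontryagin numbers are bounded by $C(n)$ times the number of Dirac eigenvalues in a fixed interval $[-\Lambda(n),\Lambda(n)]$. Nothing is assumed about the diameter, the volume or the injectivity radius. Hence one nonzero Pontryagin number forces $\lambda_1(D^2)\le\Lambda(n)^2\max|\sec|$ for every metric, even if the manifold collapses with bounded curvature. For complete spin manifolds of bounded curvature we also determine the eigenvalue counting function, up to dimensional constants, from the spin holonomy of short geodesic loops. This gives necessary and sufficient conditions for the divergence of the spectrum under an arbitrary collapse with bounded curvature, and for the discreteness of the spectrum.
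\end{abstract}
\maketitle

\section{Introduction}

The work of Cheeger, Fukaya and Gromov \cite{CG1,CG2,CFG} describes collapse with bounded sectional curvature whether or not the diameter stays bounded. The spectral theory of collapse has mostly been developed under a diameter bound. It begins with Fukaya's theorem on the Laplacian on functions \cite{FukayaLaplace}. For the Dirac operator $D$ the spin structure plays a role. Ammann and B\"ar \cite{AB}, Ammann \cite{Ammann} and Roos \cite{Roos1} showed that, when circle fibers collapse, some eigenvalues converge if the spin structure is projectable and all of them diverge if it is not. Lott \cite{Lott} treated all codimensions, and Roos \cite{Roos2} computed the limit operator over a smooth limit space. Lott also showed that if the $k$-th eigenvalue of $D^2$ on $M$ has no upper bound in terms of curvature and diameter, then $M$ has a singular fibration whose generic fiber carries no affine parallel spinor \cite[Theorem 4]{Lott}.

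Here we drop the diameter bound and ask which topological invariants keep Dirac eigenvalues from diverging. Let $\cN(\lambda)$ be the number of eigenvalues of $D$ in $[-\lambda,\lambda]$. Our main result, Theorem \ref{main}, says that every closed spin $n$-manifold with $|\sec|\le1$ satisfies
\[
|\chi(M)|+\sum_I|p_I[M]|\le C(n)\,\cN(\Lambda(n)),
\]
where the sum runs over all Pontryagin numbers. In particular, a large spectral gap of the untwisted Dirac operator forces $M$ to be rationally null-bordant.

The index theorem bounds just one characteristic number in this way, the $\hat A$-genus. Chern--Weil theory bounds all of them, but by the volume. With a diameter bound, a collapsed manifold has small volume and so its characteristic numbers vanish. Without one, the Euler characteristic still vanishes \cite{CG1,CG2}, but an example of Januszkiewicz \cite[Section 1]{CG1} shows that Pontryagin numbers need not. They are then carried by the singular orbits of the collapse, see also \cite{Yang}. A variant of this example has positive scalar curvature and collapses along tori for which the spin structure is nonprojectable. By our theorem its Dirac spectrum nevertheless cannot diverge, see Example \ref{toric}.

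We therefore replace projectability by a pointwise condition. A point is $r$-projectable if some unit spinor at it is almost fixed by the holonomy of all geodesic loops of length at most $r$. Theorem \ref{count} shows that $\cN(1/r)$ is determined, up to constants, by the number of $r$-separated points of this kind. Its proof is elementary. The main work is to pass from $D$ to its twists by tensor bundles. These can have a kernel even if $D$ has an arbitrarily large gap, because the collapsing fibers may have finite holonomy. We remove this holonomy by an Adams operation. This yields a $W^{1,\infty}$-potential which does not change the index and which makes the twisted operator coercive away from the projectable points.

Section 2 contains the estimates for short loops. In Section 3 we study the groups of Euclidean motions that arise from them as blow-up limits, and Section 4 constructs the potential by equivariant $K$-theory on the space of these groups. The two theorems are proved in Section 5. Section 6 gives consequences and examples and compares the results with earlier work.

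\section{Short loops and spin holonomy}

Throughout, $(M,g)$ is a complete spin manifold of dimension $n\ge2$ with $|\sec|\le1$, and $P\to M$ is its $\Spin(n)$-principal bundle. For a unitary representation $V$ of $\Spin(n)$ we write $VM$ for the associated bundle with the Levi-Civita connection. The spinor module is $\Sigma$. Unless we say otherwise, $C$ and $r_0$ denote a large and a small constant depending only on $n$. The group
\[
\cI\coloneqq\bbR^n\rtimes\Spin(n)
\]
acts properly on $\bbR^n$ by $(u,h)v=u+hv$.

We work on balls in the tangent space, as in \cite{BK} and \cite{CGT}. A point $p\in P_x$ identifies $T_xM$ with $\bbR^n$, and $\exp=\exp_x$ is a local diffeomorphism on the Euclidean ball $B(\pi)$. By the Gauss lemma, a curve of length $l$ starting at $\exp v$ has a unique lift starting at $v$ if $|v|+l<\pi$, and this lift stays within distance $|v|+l$ of $0$. Let $\sigma(v)\in P_{\exp v}$ be the parallel translate of $p$ along $t\mapsto\exp(tv)$, and let $\alpha$ be the connection form in the gauge $\sigma$. The standard Jacobi field estimates give, for $|v|\le1$,
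\begin{equation}\label{gauge}
d\exp_v=\sigma(v)\circ\big(1+O(|v|^2)\big),\qquad |\alpha_v|\le C|v|.
\end{equation}

A \emph{loop} at $p$ is a vector $u$ with $|u|<1$ and $\exp u=x$. We identify it with the geodesic loop $\exp(tu)$, $0\le t\le1$. There are finitely many loops at $p$. For $|v|<1$ let $\tau_u(v)$ be the endpoint of the lift of $\exp(tv)$, $0\le t\le 1$, that starts at $u$. Then $\tau_u$ is smooth, $\exp\circ\tau_u=\exp$ and $|\tau_uv|\le|u|+|v|$. Define
\[
\sigma(v)=\sigma(\tau_uv)\,h_u(v),\qquad h_u\coloneqq h_u(0),\qquad\gamma_u\coloneqq(u,h_u)\in\cI .
\]
Thus $h_u^{-1}$ is the holonomy of $u$. If a section $\varphi$ of $VM$ is written as $\varphi(\exp v)=[\sigma(v),\tilde\varphi(v)]$, then
\begin{equation}\label{equiv}
\tilde\varphi(\tau_uv)=h_u(v)\tilde\varphi(v).
\end{equation}
We write $\bar u$ for the reversed loop and put $u*u'\coloneqq\tau_u(u')$.

\begin{lem}\label{loops}
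Let $r\le r_0$. Let $u,u'$ be loops and $v,w$ vectors, all of length at most $r$.
\begin{enumerate}
\item $\tau_u$ is injective on $B(r)$ and preserves $\exp^*g$. Moreover $|\tau_uv-\gamma_uv|\le Cr^2|v|$ and $d(h_u(v),h_u)\le Cr|v|$.
\item If $\exp v=\exp w$, then $w=\tau_{u''}(v)$ for a loop $u''$ with $|u''|\le|v|+|w|$.
\item $\gamma_{\bar u}=\gamma_u^{-1}$. With $s=\min(|u|,|u'|)$, the elements $\gamma_{u*u'}$ and $\gamma_u\gamma_{u'}$ differ by at most $Cr^2s$ in $\bbR^n$ and by at most $Crs$ in $\Spin(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $h_u(\cdot)$ transforms the connection form $\tau_u^*\alpha$ into $\alpha$, so its differential is $O(r)$. By \eqref{gauge}, $d\tau_u=h_u(v)+O(r^2)=h_u+O(r^2)$. This gives (1). For (2), lift the reverse of $\exp(tv)$ starting at $w$ and let $u''$ be the endpoint.

The velocity of a geodesic is parallel, so $\bar u=-h_u^{-1}u$, and clearly $h_{\bar u}=h_u^{-1}$. Since $h_{u*u'}=h_u(u')h_{u'}$, part (1) gives the estimate in (3) with $s=|u'|$. The vector $u*u'$ is the endpoint of the lift from $0$ of the concatenation of $u$ and $u'$. Applying $\tau_{\overline{u*u'}}$ to this lift and reversing it shows that $\overline{u*u'}=\bar u'*\bar u$. The estimate for the latter product, inverted, is the estimate with $s=|u|$.
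\end{proof}

\begin{lem}\label{average}
For $r\le r_0$ and every measurable $f\ge0$ on $M$,
\[
C^{-1}\int_{B(x,r)}f\le\vol B(x,r)\fint_{B(2r)}f\circ\exp\le C\int_{B(x,2r)}f .
\]
\end{lem}

\begin{proof}
Let $j_s(y)$ be the number of preimages of $y$ in $B(s)$. For $s\le1$ the integral of $j_s$ over $M$ is comparable to $s^n$. Lifting a shortest path from $y$ to $y'$ gives $j_s(y)\le j_{s+d(y,y')}(y')$. Hence $j_{2r}(y)\le j_{5r}(y')$ for $y\in B(x,2r)$ and $y'\in B(x,r)$. Likewise $j_{2r}(y)\ge j_{r/2}(y')$ for $y\in B(x,r)$ and $y'\in B(x,r/2)$. Integrating over $y'$, we see that $j_{2r}\cdot\vol B(x,r)$ is at most $Cr^n$ on $B(x,2r)$ and at least $C^{-1}r^n$ on $B(x,r)$. The area formula gives the claim.
\end{proof}

\begin{defi}
A point $x\in M$ is \emph{$r$-projectable} if there is a unit spinor at $x$ which is moved by at most $\frac14$ by the parallel transport along every geodesic loop at $x$ of length at most $r$. We denote by $\nu(r)$ the supremum of the cardinalities of sets of $r$-projectable points with mutual distances at least $r$.
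\end{defi}

An $r$-projectable point is $r'$-projectable for all $r'<r$. Near such a point there is a spinor of small energy.

\begin{prop}\label{test}
If $r\le r_0$ and $x$ is $r$-projectable, then there is a Lipschitz spinor $\varphi\ne0$ with support in $B(x,r/2)$ and $\|\nabla\varphi\|_{L^2}\le Cr^{-1}\|\varphi\|_{L^2}$.
\end{prop}

\begin{proof}
Let $[p,\psi]$ be the given unit spinor and put $\psi_v=[\sigma(v),\psi]$. If $v,w\in B(r/2)$ have the same image under $\exp$, then $|\psi_v-\psi_w|\le\frac14+Cr^2\le\frac12$ by Lemma \ref{loops}. Choose $\beta\in C_c^\infty(B(r/2),[0,1])$ with $\beta=1$ on $B(r/4)$ and $|d\beta|\le C/r$. Summing over the preimages $v$ of a point of $M$, define
\[
f=\sum\beta(v)^2,\qquad f_1=\sum|d\beta(v)|^2,\qquad\Phi=\sum\beta(v)^2\psi_v .
\]
Then $f/2\le|\Phi|\le f$ and $|df|+|\nabla\Phi|\le C(\sqrt{ff_1}+rf)$. Put $\varphi=\Phi/\sqrt f$ where $f>0$, and $\varphi=0$ elsewhere. This spinor is continuous, with $|\varphi|^2\ge f/4$ and $|\nabla\varphi|^2\le C(f_1+r^2f)$. Since $\int f$ is comparable to $r^n$ and $\int f_1\le Cr^{n-2}$, the claim follows.
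\end{proof}

We need the opposite estimate for other bundles as well, and in the presence of a potential.

\begin{prop}\label{poincare}
Let $V$ be a unitary representation of $\Spin(n)$ and let $\delta,K>0$. There are $\eps,C_1>0$, depending only on $n,V,\delta,K$, with the following property. Let $r\le\eps$, and let $m$ be a Lipschitz section of $\End(VM)$ with $|m|\le K$ and $r|\nabla m|\le\eps$. Call $x$ \emph{stiff} if every unit vector $\psi\in V_xM$ either satisfies $|m\psi|>\delta$ or is moved by more than $\delta$ along some geodesic loop of length at most $r$. Suppose that a maximal $r$-separated subset of $M$ contains only $b<\infty$ points that are not stiff. Then
\[
\|\varphi\|_{L^2}^2\le C_1\big(r^2\|\nabla\varphi\|_{L^2}^2+\|m\varphi\|_{L^2}^2\big)
\]
on a subspace of $W^{1,2}(VM)$ of codimension at most $b\dim V$.
\end{prop}

\begin{proof}
In this proof $C$ depends on $n,V,\delta,K$, but not on $\eps\le r_0$. For a point $x$ of the separated set, fix $p\in P_x$ and put
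\[
\psi_x=\fint_{B(2r)}\tilde\varphi,\qquad e_x=\fint_{B(2r)}\big(r^2|\nabla\varphi|^2+|m\varphi|^2+\eps^2|\varphi|^2\big)\circ\exp .
\]
By \eqref{gauge} and the Euclidean Poincar\'e inequality, $\fint_{B(2r)}|\tilde\varphi-\psi_x|^2\le Ce_x$. In the gauge $\sigma$ the section $m$ varies by at most $C\eps$ on $B(2r)$, so $|m(x)\psi_x|^2\le Ce_x$. If $u$ is a loop with $|u|\le r$ and $v\in B(r)$, then \eqref{equiv} and Lemma \ref{loops} give
\[
|h_u\psi_x-\psi_x|\le|\tilde\varphi(v)-\psi_x|+Cr^2|\tilde\varphi(v)|+|\tilde\varphi(\tau_uv)-\psi_x| .
\]
As $\tau_u$ embeds $B(r)$ into $B(2r)$ and preserves $\exp^*g$, averaging over $v$ yields $|h_u\psi_x-\psi_x|^2\le Ce_x$. Therefore $|\psi_x|^2\le Ce_x$ if $x$ is stiff.

At the other $b$ points we impose the linear condition $\psi_x=0$. Then $\fint_{B(2r)}|\tilde\varphi|^2\le Ce_x$ at every point of the set. The balls $B(x,r)$ cover $M$, and the balls $B(x,2r)$ have bounded overlap by volume comparison. Applying Lemma \ref{average} and summing, we obtain
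\[
\|\varphi\|^2\le C\big(r^2\|\nabla\varphi\|^2+\|m\varphi\|^2+\eps^2\|\varphi\|^2\big).
\]
For small $\eps$ the last term is absorbed.
\end{proof}

\section{Limit groups}

Let $\cC$ be the space of closed subsets of $\cI$ containing the identity, with the Chabauty topology. This topology is generated by the conditions of meeting a given open set and of missing a given compact set. The space $\cC$ is compact and metrizable. The group $\Spin(n)$ acts on it by conjugation, and the action factors through $\SO(n)$. For $p\in P$ and $\rho>0$ we record the loops at scale $\rho$ in
\[
\Gamma_\rho(p)\coloneqq\{(u/\rho,h_u):u\text{ is a loop at }p\}\in\cC .
\]
For $a\in\Spin(n)$ we have $\Gamma_\rho(pa)=a^{-1}\Gamma_\rho(p)a$. Let $\cA\subset\cC$ be the set of all limits $\lim\Gamma_{\rho_i}(p_i)$ with $\rho_i\to0$, where the underlying $n$-manifolds may vary with $i$. The set $\cA$ is compact and invariant, and it depends only on $n$. By compactness of $\cC$,
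\begin{equation}\label{near}
\parbox{0.8\textwidth}{every neighborhood of $\cA$ contains $\Gamma_\rho(p)$ for all $M$ and all $p$, once $\rho$ is small enough.}
\end{equation}

The next lemma is a blow-up form of Fukaya's theorem that limits of local fundamental pseudogroups have nilpotent Lie algebra \cite{FukayaBoundary}. We include a proof, which uses Gromov's method of iterated commutators \cite{BK}.

\begin{lem}\label{abelian}
Every $\cG\in\cA$ is a closed subgroup of $\cI$, and its Lie algebra $\fg$ is abelian.
\end{lem}

\begin{proof}
Let $\cG=\lim\Gamma_i$ with $\Gamma_i=\Gamma_{\rho_i}(p_i)$, and let $|\gamma|$ denote the distance of $\gamma\in\cI$ from the identity. By Lemma \ref{loops}, $\Gamma_i$ is closed under inversion, and for $\gamma,\gamma'\in\Gamma_i$ in a fixed bounded set
\begin{equation}\label{product}
\gamma*\gamma'=\gamma\gamma'+O\big(\rho_i^2\min(|\gamma|,|\gamma'|)\big).
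\end{equation}
So $\cG$ is a subgroup.

Let $\gamma\in\cG$ be so close to the identity that $T=\Ad_\gamma-1$ has spectral radius less than $\frac14$ on the Lie algebra $\fri$ of $\cI$. Write $\fri=\fri_0\oplus\fri_1$, where $T$ is nilpotent on $\fri_0$ and invertible on $\fri_1$. Suppose that $T$ is not nilpotent on $\fg$, so that $\fg\cap\fri_1\ne0$. Choose a norm on $\fri_1$ and $\theta>0$ with $\theta\|\xi\|\le\|T\xi\|\le\frac14\|\xi\|$. Choose a norm on $\fri_0$ with $\|T\xi\|\le\frac\theta4\|\xi\|$, and give $\fri$ the maximum of the two norms.

Take $\gamma_i\in\Gamma_i$ with $\gamma_i\to\gamma$. For $\zeta=e^\xi\in\Gamma_i$ near the identity, Lemma \ref{loops}(2) provides $\zeta'\in\Gamma_i$, in a fixed bounded set, with $\zeta'*(\zeta*\gamma_i)=\gamma_i*\zeta$. By \eqref{product},
\[
\zeta'=\gamma_i\zeta\gamma_i^{-1}\zeta^{-1}+O\big(\rho_i^2(|\zeta|+|\zeta'|)\big).
\]
Hence $|\zeta'|=O(|\zeta|)$. Moreover there is $\eps>0$ such that for all large $i$ and $\|\xi\|\le\eps$ we have $\zeta'=e^{\xi'}$ with $\|\xi'-T\xi\|\le\frac\theta4\|\xi\|$. If $\xi$ lies in the cone $\|\xi_0\|<\|\xi_1\|$, then
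\[
\|\xi'_0\|\le\tfrac12\theta\|\xi\|<\tfrac34\theta\|\xi\|\le\|\xi_1'\|\le\tfrac12\|\xi\| .
\]
So $\xi'$ lies in the cone as well and is shorter than $\xi$. Since $\fg\cap\fri_1\ne0$, for large $i$ there is an element of $\Gamma_i$ with which to start. Iterating, we obtain infinitely many elements of the finite set $\Gamma_i$, a contradiction.

By Engel's theorem $\fg$ is nilpotent. Its image in $\mathfrak{so}(n)$ is therefore abelian. This image acts on $\fg\cap\bbR^n$ by maps that are skew-symmetric and nilpotent, hence zero. The bracket of $(t,A),(t',A')\in\fg$ is the translation $At'-A't$. It lies in $\fg\cap\bbR^n$ and is orthogonal to this space, so it vanishes.
\end{proof}

\begin{defi}
For $\cG\in\cA$ let $L(\cG)\coloneqq\fg\cap\bbR^n$ and
\[
F(\cG)\coloneqq\{h\in\Spin(n):(0,h)\in\cG\text{ and $h$ fixes $L(\cG)^\perp$ pointwise}\}.
\]
\end{defi}

One should think of $F(\cG)$ as the holonomy group of a generic collapsing fiber. It fixes the point $\cG\in\cA$, and it depends equivariantly on $\cG$.

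\begin{lem}\label{finite}
The groups $F(\cG)$ are finite, and the set of pairs $(\cG,h)$ with $h\in F(\cG)$ is closed in $\cA\times\Spin(n)$.
\end{lem}

\begin{proof}
The group $F(\cG)$ is compact. Its Lie algebra annihilates $L(\cG)^\perp$ by definition and $L(\cG)$ by Lemma \ref{abelian}, so it is zero. Let $\cG_i\to\cG$ and $h_i\to h$ with $h_i\in F(\cG_i)$. Then $(0,h)\in\cG$. Along a subsequence, $L(\cG_i)$ converges to a subspace $L'\subset L(\cG)$, and $h$ fixes $L'^\perp\supset L(\cG)^\perp$.
\end{proof}

\begin{lem}\label{generic}
If $-1\notin F(\cG)$, then there is $v\in\bbR^n$ such that $h\in F(\cG)$ for every $(u,h)\in\cG$ that fixes $v$.
\end{lem}

\begin{proof}
As $\fg$ is abelian, there is an orthogonal splitting $\bbR^n=U_0\oplus U_1\oplus\dots\oplus U_l$ such that the linear part of $\xi\in\fg$ is zero on $U_0$ and equals $\chi_j(\xi)J_j$ on $U_j$ for $j\ge1$. Here $J_j$ is a complex structure, and the linear forms $\chi_j$ are nonzero and distinct up to sign. A generic $\xi$ has exactly one zero $c$ on $\bbR^n/U_0\cong U_0^\perp$, and $c$ is then a common zero of $\fg$. If $w_j$ denotes the $U_j$-component of $v-c$, the value of the Killing field $\xi$ at $v$ is
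\begin{equation}\label{killing}
\xi(v)=t(\xi)+\sum_{j\ge1}\chi_j(\xi)J_jw_j,\qquad t(\xi)\in U_0 .
\end{equation}
Since $\cG$ normalizes $\fg$, it preserves $c+U_0$, and its linear parts permute $U_1,\dots,U_l$.

The principal orbits of the proper action of $\cG$ form an open dense set. Choose $v$ in it such that $|w_1|,\dots,|w_l|$ are nonzero and distinct, and let $(u,h)\in\cG$ fix $v$. Then $h$ fixes $w_1+\dots+w_l$, so it preserves every $U_j$. The orbit is principal, so $h$ acts trivially on its normal space. This means $\im(h-1)\subset\fg(v)$.

Suppose that $h$ is nontrivial on some $U_j$ with $j\ge1$. By \eqref{killing}, $h|_{U_j}$ is the reflection in the hyperplane orthogonal to $J_jw_j$, and $J_jw_j=\xi(v)$ for some $\xi\in\fg$. This reflection conjugates $J_j$ to $\pm J_j$, which forces $\dim U_j=2$. By \eqref{killing} again, $\xi$ generates the unit speed rotation about $c$ in the single plane $U_j$. Hence $(0,-1)=e^{2\pi\xi}\in\cG$, contrary to the assumption.

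Therefore $\im(h-1)\subset U_0\cap\fg(v)$, and this space lies in $L(\cG)$ by \eqref{killing}. So $h$ fixes $L(\cG)^\perp$. Finally $u=v-hv\in L(\cG)$, whence $(0,h)\in\cG$.
\end{proof}

Let $\cA_0$ be the set of those $\cG\in\cA$ for which $F(\cG)$ fixes no nonzero element of $\Sigma$. All other limit groups produce projectable points.

\begin{prop}\label{nearby}
Every $\cG\in\cA\setminus\cA_0$ has an open neighborhood $\cV$ in $\cC$ and constants $R,\kappa,\rho_0>0$ with the following property. If $\rho\le\rho_0$, $p\in P_x$ and $\Gamma_\rho(p)\in\cV$, then $B(x,R\rho)$ contains a $\kappa\rho$-projectable point.
\end{prop}

\begin{proof}
Let $\psi$ be a unit spinor fixed by $F(\cG)$. Then $-1\notin F(\cG)$, and we take $v$ from Lemma \ref{generic}. For small $\kappa$ the compact set
\[
Q=\{(u,h)\in\cI:|u+hv-v|\le3\kappa,\ |h\psi-\psi|\ge\tfrac18\}
\]
misses $\cG$. Let $\cV$ consist of the elements of $\cC$ that miss $Q$, and put $R=|v|+1$.

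Consider a geodesic loop at $y=\exp(\rho v)$ of length at most $\kappa\rho$. Its lift from $\rho v$ ends at a point $w$ with $|w-\rho v|\le2\kappa\rho$. By Lemma \ref{loops}, $w=\tau_u(\rho v)$ for a loop $u$ at $p$ of length $O(\rho)$, and $|\gamma_u(\rho v)-\rho v|\le2\kappa\rho+O(\rho^3)\le3\kappa\rho$. As $\Gamma_\rho(p)$ misses $Q$, we get $|h_u\psi-\psi|<\frac18$. By \eqref{gauge} and Lemma \ref{loops}, the holonomy of the loop at $y$ in the frame $\sigma(\rho v)$ is $h_u^{-1}+O(\rho^2)$. For small $\rho$ it moves $\psi$ by at most $\frac14$.
\end{proof}

\section{Induced potentials}

Let $G$ be a compact Lie group and $X$ a compact metrizable $G$-space. Suppose that each $z\in X$ is assigned a finite subgroup $F_z$ of its stabilizer, such that $F_{az}=aF_za^{-1}$ and $\{(z,h):h\in F_z\}$ is closed. By a theorem of Montgomery and Zippin \cite[II.5.6]{Bredon}, a subgroup lying in a small neighborhood of $F_z$ is conjugate, by an element near the identity, to a subgroup of $F_z$. Hence the order $|F_z|$ is upper semicontinuous and bounded, and $F_z$ depends continuously on $z$ on any set where its order is constant.

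A \emph{pair} $(W,\mu)$ consists of a finite dimensional $\bbZ_2$-graded unitary representation $W$ of $G$ and a continuous equivariant map $\mu$ from $X$ to the odd self-adjoint endomorphisms of $W$. Its \emph{class} is $[W^+]-[W^-]$ in the representation ring $R(G)$. We call the pair \emph{reduced at $z$} if $F_z$ acts trivially on $\ker\mu(z)$.

This is an open condition on $z$. Indeed, let $z_i\to z$, and let $w_i\in\ker\mu(z_i)$ be unit vectors with $\sum_{h\in F_{z_i}}hw_i=0$. A subsequence converges to a unit vector $w\in\ker\mu(z)$ with $h_1w+\dots+h_lw=0$ for some $h_1,\dots,h_l\in F_z$. So $F_z$ does not fix $w$.

We write $\psi^k$ for the Adams operations, and use the basic facts on equivariant $K$-theory from \cite{Segal}.

\begin{prop}\label{adams}
For every $E\in R(G)$ there are an integer $k\ge1$ and a pair of class $\psi^kE$ that is reduced at every point of $X$.
\end{prop}

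We first treat a constant finite group. If a normal subgroup $F$ of $H$ acts trivially on a space, every $H$-bundle splits into its $F$-invariant part and the complement. This gives a natural splitting $K_H=K'\oplus K''$, and the Adams operations preserve $K'$.

\begin{lem}\label{nilpotent}
Let $F$ be a finite normal subgroup of a compact Lie group $H$, and let $(Y,Y_0)$ be a compact $H$-pair on which $F$ acts trivially. For every $o\in K_H(Y,Y_0)$ there is $k\ge1$ with $\psi^ko\in K'(Y,Y_0)$.
\end{lem}

\begin{proof}
Passing to $Y/Y_0$, we may assume that $Y_0$ is empty. Then $o$ is pulled back from the $F$-fixed set in a product of two Grassmannians of representations of $H$. This set is a closed smooth $H$-manifold, hence a finite $H$-CW complex \cite{Illman}. So we may assume that $Y$ is such a complex.

Put $a=|\Aut F|$ and $e=a|F|$. For $h\in H$ and $f\in F$ we have $(hf)^a=h^af'$ with $f'\in F$, and $h^a$ centralizes $F$. Thus $(hf)^e=h^e$. If $F\subset H_1\subset H$, then $\psi^e$ maps every character of $H_1$ to a function that is constant on the cosets of $F$. Hence $\psi^eR(H_1)\subset R(H_1/F)$.

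The relative $K_H$-group of a cell $H/H_1\times D^d$ is $R(H_1)\otimes\tilde K(S^d)$, and its subgroup $K'$ is $R(H_1/F)\otimes\tilde K(S^d)$. So $\psi^e$ vanishes on $K_H/K'$ for every cell. The functor $K_H/K'$ is half exact, being a direct summand of $K_H$. By induction on the number $l$ of cells, $(\psi^e)^l$ vanishes on $K_H(Y)/K'(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{adams}]
We begin by lifting the Adams operations to pairs, following Atiyah \cite{Atiyah}. Let $q$ be a prime. On the graded tensor power $W^{\otimes q}$ let $\mu_i$ be $\mu$ acting on the $i$-th factor. The $\mu_i$ anticommute, so $\mu_1+\dots+\mu_q$ has kernel $(\ker\mu)^{\otimes q}$. This sum commutes with $G$ and with the cyclic permutation. Let $\Psi_q(W,\mu)$ be the direct sum of the $1$-eigenspace of this permutation and its $e^{2\pi i/q}$-eigenspace, the latter with reversed grading. It is reduced wherever $(W,\mu)$ is.

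The same construction applies to a graded $G$-bundle over a compact space $Y$ with an odd self-adjoint endomorphism that is invertible over a closed invariant set $Y_0$. It induces $\psi^q$ on $K_G(Y,Y_0)$. For $Y_0=\emptyset$ this is Atiyah's formula for $\psi^q$, an identity between Schur functors which holds equally in the presence of $G$. The relative case follows: after adding an everywhere invertible summand the data descend to $Y/Y_0$, and $K_G(Y,Y_0)$ injects into $K_G(Y/Y_0)$. For a product $k$ of primes we let $\Psi_k$ be the corresponding composition.

The sets $X_j=\{z:|F_z|\ge j\}$ are closed and invariant, $X_1=X$, and $X_j$ is empty for large $j$. We start with a pair $(W,0)$ of class $E$ and argue by descending induction on $j$. Suppose that $(W,\mu)$ is reduced on $X_{j+1}$. The points of $X_j$ where it is not reduced form a compact invariant set disjoint from $X_{j+1}$. Let $Y$ be a compact invariant neighborhood of this set in $X_j$ that is still disjoint from $X_{j+1}$, and let $Y_0$ be its boundary in $X_j$.

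On $Y$ the groups $F_z$ vary continuously. So the trivial bundle with fiber $W$ splits over $Y$ as $W'\oplus W''$, where $W'_z=W^{F_z}$. In the same way $K_G(Y,Y_0)=K'\oplus K''$. The map $\mu$ preserves the splitting and is invertible on $W''$ over $Y_0$. This defines a class
\[
o(W,\mu)\coloneqq[W'',\mu]\in K''.
\]
The bundle $W^{\otimes q}$ is the sum of $W'^{\otimes q}$, of $W''^{\otimes q}$ and of mixed terms. The groups $F_z$ act trivially on the first summand. The mixed terms are invertible over $Y_0$ and are permuted freely by the cyclic group, so their contributions to the two eigenspaces cancel. Therefore $o(\Psi_q(W,\mu))\equiv\psi^qo(W,\mu)$ modulo $K'$. As $\psi^q$ preserves $K'$, we get for all $k$
\[
o(\Psi_k(W,\mu))\equiv\psi^ko(W,\mu)\mod K' .
\]

The conjugacy class of $F_z$ is locally constant on $Y$. The part of $Y$ where it is the class of $F$ equals $G\times_H\{z\in Y:F_z=F\}$, where $H$ is the normalizer of $F$. Applying Lemma \ref{nilpotent} to these finitely many parts, we find $k$ with $o(\Psi_k(W,\mu))=0$. We replace $(W,\mu)$ by $\Psi_k(W,\mu)$.

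The vanishing of $o$ means the following. Add to $W$ a suitable representation in both degrees, with $\mu$ interchanging the two copies. Then the invertible map $\mu|_{W''}$ over $Y_0$ extends to an invertible, odd, self-adjoint, equivariant endomorphism of $W''$ over $Y$. We use this extension on $W''$ over $Y$, and leave $\mu$ unchanged on $W'$ and on $X_j\setminus Y$. The resulting map is continuous on $X_j$, and it extends to $X$ by Tietze's theorem and averaging. The new pair is reduced on $X_j$, and its class is $\psi^k$ of the previous one.
\end{proof}

An equivariant function on $\cC$ induces a tensor field on every manifold. We need a bound for its derivative.

\begin{lem}\label{induced}
Let $(W,\mu)$ be a pair over $\cA$ for $G=\SO(n)$, and let $\delta>0$. There are a pair $(W,\mu')$ over $\cC$ with $|\mu'-\mu|\le\delta$ on $\cA$, and a constant $K$, such that for every $M$ and every $\rho\le1/K$ the function
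\[
m(p)\coloneqq\mu'(\Gamma_\rho(p))
\]
defines a Lipschitz section of $\End(WM)$ with $|m|\le K$ and $|\nabla m|\le K/\rho$.
\end{lem}

\begin{proof}
The functions $f_\beta(\Gamma)=\max_\Gamma\beta$, for $0\le\beta\in C_c^\infty(\cI)$, are continuous on $\cC$ and separate points. By the Stone--Weierstrass theorem we can approximate $\mu$ on $\cA$ by a polynomial in finitely many $f_\beta$ with odd self-adjoint coefficients. Let $\mu'$ be its average over $\SO(n)$. Then $m$ is equivariant and bounded.

Right translation preserves horizontal curves. So it suffices to bound the Lipschitz constant of $f_\beta(\Gamma_\rho(p(t)))$ along a horizontal unit speed curve $p(t)$. For small $\rho$ only loops of length less than $\frac12$ contribute. Such a loop has no conjugate points, so it continues to a smooth family $u(t)$. The variation field $J$ is a Jacobi field on $[0,1]$ with $|J(0)|=|J(1)|=1$, hence $|J|+|J'|\le C$. Therefore $|\dot u|=|J'(0)|\le C$. The derivative of the holonomy is an integral of the curvature evaluated on $J$ and the velocity of the loop, so it is bounded too. Thus $(u/\rho,h_u)$ moves with speed at most $C/\rho$.
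\end{proof}

\section{Dirac operators with and without potential}

Let $\cN(\lambda)$ be the dimension, possibly infinite, of the spectral subspace of $D$ for $[-\lambda,\lambda]$. On a closed manifold this is the number of eigenvalues in that interval, counted with multiplicity.

\subsection{The case of the spin Dirac operator}

\begin{thm}\label{count}
There are constants $r_0,C>0$, depending only on $n$, such that for every complete spin $n$-manifold with $|\sec|\le1$ and all $r\le r_0$
\[
2^{-[n/2]}\,\cN\Big(\frac1{Cr}\Big)\le\nu(r)\le\cN\Big(\frac Cr\Big).
\]
\end{thm}

\begin{proof}
For $r$-separated $r$-projectable points, the spinors of Proposition \ref{test} have disjoint supports. So $\|D\varphi\|\le Cr^{-1}\|\varphi\|$ on their span, which gives the right inequality.

For the left one we may assume $\nu(r)<\infty$. We apply Proposition \ref{poincare} with $V=\Sigma$, $m=0$ and $\delta=\frac14$. A point is stiff exactly if it is not $r$-projectable, so $b\le\nu(r)$. By the Schr\"odinger--Lichnerowicz formula, the spectral subspace for $[-\lambda,\lambda]$ lies in $W^{1,2}$, and $\|\nabla\varphi\|^2\le(\lambda^2+n^2)\|\varphi\|^2$ on it. If its dimension exceeds $2^{[n/2]}\nu(r)$, then $1\le C_1r^2(\lambda^2+n^2)$. This is false for $\lambda=1/(Cr)$ if $C$ is large and $r_0$ is small.
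\end{proof}

\subsection{The case of twisted Dirac operators}

Let $n$ be even, and let $\omega$ be the complex volume element, which grades $\Sigma$. For a graded representation $W$ of $\SO(n)$ let $D_W$ be the twisted Dirac operator on $\Sigma M\otimes WM$. We give this bundle the product grading.

\begin{thm}\label{twisted}
Let $E\in R(\SO(n))$. There are an integer $k\ge1$, a graded representation $W$ of class $\psi^kE$ and constants $C,\Lambda$, all depending only on $n$ and $E$, with the following property. On every closed spin $n$-manifold with $|\sec|\le1$ there is an odd symmetric $W^{1,\infty}$-potential $Z$ on $\Sigma M\otimes WM$ such that
\[
\dim\ker(D_W+Z)\le C\,\cN(\Lambda).
\]
\end{thm}

\begin{proof}
All constants in this proof depend only on $n$ and $E$. By Lemma \ref{finite} we may apply Proposition \ref{adams} to $G=\SO(n)$, $X=\cA$ and the images of the groups $F(\cG)$ in $\SO(n)$. We obtain a pair $(W,\mu)$ of class $\psi^kE$ such that $F(\cG)$ acts trivially on $\ker\mu(\cG)$ for all $\cG\in\cA$. Put $V=\Sigma\otimes W$, and let $\mu$ act on the second factor.

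We claim that there is $\delta>0$ such that for all $\cG\in\cA_0$ and all unit vectors $\phi\in V$,
\begin{equation}\label{delta}
|\mu(\cG)\phi|>2\delta\quad\text{or}\quad|h\phi-\phi|>\delta\text{ for some }h\in F(\cG).
\end{equation}
Otherwise there are counterexamples $\cG_i,\phi_i$ with $\delta=1/i$. The orders of the groups $F(\cG_i)$ are bounded. So we may assume that $\cG_i\to\cG\in\cA$, that $\phi_i\to\phi$, and that $F(\cG_i)$ has a fixed number $l$ of elements, which converge to $h_1,\dots,h_l\in F(\cG)$. Then $\phi\in\Sigma\otimes\ker\mu(\cG)$ and $h_j\phi=\phi$ for all $j$. The sum of the elements of $F(\cG_i)$ vanishes on $\Sigma$, because $\cG_i\in\cA_0$. Hence $h_1+\dots+h_l$ vanishes on $\Sigma$. It then vanishes on $\Sigma\otimes\ker\mu(\cG)$, since each $h_j$ acts trivially on the second factor. This gives $l\phi=0$, a contradiction.

Let $\mu'$ and $K$ be given by Lemma \ref{induced} for this $\delta$. Let $\eps$ and $C_1$ be given by Proposition \ref{poincare} for $V,\delta,K$. Fix $\eta>0$ with
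\[
K\eta\le\eps\qquad\text{and}\qquad nC_1K\eta\le\tfrac14 .
\]
Let $\cU$ be the set of $\Gamma\in\cC$ such that every unit vector $\phi\in V$ satisfies $|\mu'(\Gamma)\phi|>\delta$, or $|h\phi-\phi|>\delta$ for some $(u,h)\in\Gamma$ with $|u|<\eta$. This set is open, because the unit sphere of $V$ is compact. It contains $\cA_0$ by \eqref{delta}.

We cover the compact set $\cA\setminus\cU$ by finitely many sets $\cV_j$ from Proposition \ref{nearby}, and choose $R,\kappa,\rho_0$ that work for all of them. By \eqref{near} we can fix $\rho\le\min(\rho_0,1/K)$ so small that $\Gamma_\rho(p)$ always lies in $\cU$ or in some $\cV_j$. Put $r=\eta\rho$. The Schr\"odinger--Lichnerowicz formula gives $D_W^2\ge\nabla^*\nabla-C_2$. In choosing $\rho$ we also require $r\le\eps$, $C_1C_2r^2\le\frac14$, and $\kappa\rho\le r_0$ with $r_0$ from Theorem \ref{count}.

Now let $M$ be given. Let $m$ be the section of Lemma \ref{induced}, so that $r|\nabla m|\le K\eta\le\eps$, and put
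\[
Z\coloneqq r^{-1}\,\omega\otimes m .
\]
Since $\omega$ anticommutes with Clifford multiplication, the anticommutator of $D_W$ and $\omega\otimes m$ has order zero and norm at most $n|\nabla m|$. Therefore
\begin{equation}\label{square}
r^2\|(D_W+Z)\varphi\|^2\ge r^2\|\nabla\varphi\|^2+\|m\varphi\|^2-(C_2r^2+nK\eta)\|\varphi\|^2 .
\end{equation}
Choose a maximal $r$-separated subset of $M$, and let $b$ be the number of its points that are not stiff. On the subspace given by Proposition \ref{poincare}, the right side of \eqref{square} is at least $\|\varphi\|^2/(2C_1)$. Hence $\dim\ker(D_W+Z)\le b\dim V$.

If $p\in P_x$ and $\Gamma_\rho(p)\in\cU$, then $x$ is stiff. So by Proposition \ref{nearby} each of the $b$ points has distance at most $R\rho$ from a $\kappa\rho$-projectable point. These $b$ points therefore lie in a union of at most $\nu(\kappa\rho)$ balls of radius $(R+\kappa)\rho$. They are $\eta\rho$-separated, so volume comparison gives $b\le C\nu(\kappa\rho)$. By Theorem \ref{count}, $\nu(\kappa\rho)\le\cN(\Lambda)$ with $\Lambda=C/(\kappa\rho)$.
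\end{proof}

\begin{thm}\label{main}
For every $n$ there are constants $C(n)$ and $\Lambda(n)$ such that every closed Riemannian spin $n$-manifold with $|\sec|\le1$ satisfies
\[
|\chi(M)|+\sum_I|p_I[M]|\le C(n)\,\cN(\Lambda(n)).
\]
In particular, if the Euler characteristic or some Pontryagin number of a closed spin manifold is nonzero, then for every metric and every spin structure
\[
\lambda_1(D^2)\le\Lambda(n)^2\max|\sec| .
\]
\end{thm}

\begin{proof}
For odd $n$ the left side is zero, so let $n$ be even. Let $c\in H^{2j}(B\SO(n);\bbQ)$. The Chern character maps $R(\SO(n))\otimes\bbQ$ onto $H^{\le2j}(B\SO(n);\bbQ)$. Indeed, this is clear for a maximal torus, and one then averages over the Weyl group. So there are $E\in R(\SO(n))$ and an integer $d\ge1$ such that $\ch E=d\cdot c$ up to terms of higher degree. With $k$, $W$ and $Z$ from Theorem \ref{twisted},
\begin{equation}\label{leading}
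\hat A\cdot\ch(\psi^kE)=d\,k^j\,c+\text{terms of higher degree}.
\end{equation}
Now let $2j=n$. The potential $Z$ is odd and bounded, so it does not change the index of $D_W$ with respect to the product grading. The index theorem \cite{AS3} gives
\[
|c[M]|\le d\,k^{j}\,|c[M]|=|\ind(D_W+Z)|\le C\,\cN(\Lambda).
\]
We apply this to the Euler class and to the finitely many monomials of degree $n$ in the Pontryagin classes. The last statement follows by scaling.
\end{proof}

\section{Discussion}

Theorem \ref{count} decides when the spectrum diverges, in every codimension and without a diameter bound.

\begin{cor}\label{diverge}
\begin{enumerate}
\item Let $(M_a)$ be a sequence of closed spin $n$-manifolds with $|\sec|\le1$, and let $Z_a$ be symmetric potentials on $\Sigma M_a$ that are uniformly bounded in $L^\infty$. The distance from $0$ to the spectrum of $D_a+Z_a$ tends to infinity if and only if, for every $r>0$, only finitely many $M_a$ contain an $r$-projectable point.
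\item The Dirac operator of a connected complete spin manifold with $|\sec|\le1$ has discrete spectrum if and only if, for every $r>0$, the set of $r$-projectable points is bounded.
\end{enumerate}
\end{cor}

\begin{proof}
The potentials move the spectrum by a bounded amount. So the first condition in (1) says that for each $\lambda$ we have $\cN(\lambda)=0$ on $M_a$ for large $a$. In (2), the spectrum is discrete if and only if $\cN(\lambda)<\infty$ for all $\lambda$, and $\nu(r)$ is finite if and only if the $r$-projectable points form a bounded set. Both claims now follow from Theorem \ref{count}.
\end{proof}

The potential in Theorem \ref{twisted} is given by a universal local formula, so the proof also works in families.

\begin{cor}
Let $n$ be even and $c\in H^{2j}(B\SO(n);\bbQ)$. There is a constant $\Lambda(n,c)$ with the following property. Let $\pi$ be a smooth fiber bundle over a closed manifold, with closed $n$-dimensional fibers and a spin structure on the vertical tangent bundle $T_\pi$. Suppose that $T_\pi$ has a metric for which every fiber has $|\sec|\le1$ and no Dirac eigenvalue in $[-\Lambda(n,c),\Lambda(n,c)]$. Then the generalized Miller--Morita--Mumford class $\pi_!\,c(T_\pi)$ vanishes.
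\end{cor}

\begin{proof}
Choose $E$ as in the proof of Theorem \ref{main}. Short loops and their holonomy depend continuously on the metric and the base point. So the operators $D_W+Z$ on the fibers form a continuous family. They are invertible by Theorem \ref{twisted}. The families index theorem \cite{AS4} gives $\pi_!(\hat A\cdot\ch\psi^kE)=0$, and the claim follows from \eqref{leading}.
\end{proof}

For circle fibers and bounded diameter, a nonprojectable spin structure makes the whole spectrum diverge \cite{Ammann,Roos1}. The next example, modeled on that of Januszkiewicz, shows that there is no such statement for a general collapse.

\begin{ex}\label{toric}
Let $X$ be the projective bundle of $\mathcal O(2)\oplus\bbC^3$ over $\bbC P^3$. Its cohomology ring is $\bbZ[a,b]/(a^4,b^3(b+2a))$. Its stable Chern roots are $a$ four times, $b$ three times, and $b+2a$. Their sum is even, so $X$ is spin. The sum of their sixth powers is a polynomial in the Pontryagin classes, and it equals
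\[
3b^6+(b+2a)^6=(-24+80)\,a^3b^3\ne0 .
\]
Shrinking the fibers gives $X$ positive scalar curvature. Moreover $X$ is toric, and near each of the $16$ fixed points the action of $T^6$ is the standard one on $\bbC^6$, up to an automorphism of $T^6$.

Take two copies of $X$ with the same orientation and remove invariant balls around the fixed points. Glue corresponding boundary spheres by $(z_1,z_2,\dots,z_6)\mapsto(\bar z_1,z_2,\dots,z_6)$. The resulting manifold $M^{12}$ arises from $X\sqcup X$ by oriented $0$-surgeries. So it is spin and has a nonzero Pontryagin number. It has positive scalar curvature by \cite{GL}, hence $\hat A(M)=0$, and also $\chi(M)=0$.

The gluing maps normalize the torus actions, and no fixed points remain. Thus $M$ has an F-structure of positive rank. By \cite{CG1} it carries metrics with $|\sec|\le1$ whose injectivity radius tends to zero uniformly. Each of the two tori contains a circle with a fixed component of codimension two, so neither action lifts to any spin structure. Nevertheless, by Theorem \ref{main}, every metric on $M$ with $|\sec|\le1$ has a Dirac eigenvalue in $[-\Lambda(12),\Lambda(12)]$.
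\end{ex}

\begin{ex}
The potential cannot be omitted from the argument. Consider the closed flat $3$-manifold with holonomy $\bbZ_3$. Give it the spin structure obtained by lifting the generating rotation to an element of order three. This element has the eigenvalues $e^{\pm2\pi i/3}$ on $\Sigma$. So $D$ has no kernel, and its gap becomes arbitrarily large when the metric is scaled down. But $\Sigma M\otimes TM$ has parallel sections at every scale. The product with a circle carrying a parallel spinor is an example of even dimension.
\end{ex}

The upper curvature bound in Theorem \ref{main} is needed as well. A small $\mathbb HP^2$ has positive curvature, signature one and an arbitrarily large spectral gap.

Ballmann, Br\"uning and Carron \cite{BBC} bounded the first eigenvalue of a connection Laplacian from below in terms of holonomy, with constants that involve the diameter. Theorem \ref{count} is a two-sided estimate of this kind for the whole counting function, with constants independent of the diameter. The essential spectrum of $D$ was determined by B\"ar \cite{BaerHyp} for hyperbolic manifolds of finite volume, and by Lott \cite[Theorem 5]{Lott} for finite volume and pinched negative curvature. Corollary \ref{diverge} tells when it is empty for any complete manifold of bounded curvature.

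Upper bounds for Dirac eigenvalues are often obtained by the method of Vafa and Witten \cite{VW}, see for example \cite{BaerRad}. There a twisting connection is compared with a trivial one. In a collapse this comparison is not uniform, since arbitrarily short loops can have large holonomy. Sections 3 and 4 take its place.

In contrast to \cite{Lott,Roos1,Roos2}, we do not identify a limit operator. The constants in Theorem \ref{count} can be made explicit, but those in Theorem \ref{main} come from a compactness argument. The Adams operation also loses torsion information, and we do not know whether a large spectral gap forces the spin bordism class itself to vanish.

\end{document}
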